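\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\Y}{\mathcal Y}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Harmonic functions and negative Ricci curvature]{Harmonic functions on Hadamard manifolds of negative Ricci curvature. The Dirichlet problem at infinity and the Liouville property}
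\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Hadamard manifold of bounded curvature whose $k$-th intermediate Ricci curvature is bounded above by a negative constant. For $k=1$ the Dirichlet problem at infinity is solvable by the theorem of Anderson and Sullivan, and $k=3$ is the first case that includes symmetric spaces of higher rank. We prove that the Dirichlet problem remains solvable for $k=2$, although $M$ may then contain flats. For $k=3$ we construct, in every dimension $n\geq4$, negatively curved examples on which all bounded harmonic functions are constant. In particular, pinched negative Ricci curvature forces the existence of non-constant bounded harmonic functions on an $n$-dimensional Hadamard manifold if and only if $n\leq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a Hadamard manifold of dimension $n$, that is, a complete, simply connected Riemannian manifold with sectional curvature $\sec\leq0$. The basic examples are the symmetric spaces $\X=G/K$ of non-compact type. Analysis at infinity on $\X$ can be carried out on the Oshima compactification \cite{oshima}, as was done by Parthasarathy and Ramacher \cite{pr} for semigroup and resolvent kernels. The closed orbit $G/P$ of this compactification carries all bounded harmonic functions, by Furstenberg's Poisson formula \cite{furstenberg}. These constructions depend on the group $G$, and it is natural to ask how much of the boundary theory is due to the curvature of $\X$ alone.

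In rank one the answer is classical. Anderson \cite{anderson} and Sullivan \cite{sullivan} proved that, if $\sec$ is pinched between two negative constants, every continuous function on the sphere at infinity $M(\infty)$ has a harmonic extension. In higher rank there are flats, and only sums of sectional curvatures are negative. For $1\leq k\leq n-1$ write $\Ric_k\leq -c$ if
\begin{equation*}
\sec(v,e_1)+\dots+\sec(v,e_k)\leq -c\qquad\text{for all orthonormal vectors } v,e_1,\dots,e_k,
\end{equation*}
and consider the conditions
\begin{equation}
\label{eq:Ck}
-b\leq\sec\leq0,\qquad \Ric_k\leq-c\qquad\text{for some constants } b,c>0. \tag{$\mathrm C_k$}
\end{equation}
They become weaker as $k$ grows. Condition $(\mathrm C_1)$ is that of Anderson and Sullivan. Condition $(\mathrm C_{n-1})$ says that the Ricci curvature of the Hadamard manifold $M$ is pinched between two negative constants, and holds for every $\X$. No symmetric space of higher rank satisfies $(\mathrm C_2)$, while $\HH^2\times\HH^2$ and $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$ satisfy $(\mathrm C_3)$.

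In this paper we determine, for all $n$ and $k$, whether $(\mathrm C_k)$ produces bounded harmonic functions. We show in Theorem \ref{thm:1} that \emph{under $(\mathrm C_2)$ the Dirichlet problem at infinity is solvable}. Under $(\mathrm C_3)$ one might expect, by analogy with $G/P$, that some part of the boundary still carries harmonic functions. This is not so. By Theorem \ref{thm:2}, \emph{for every $n\geq4$ there is a Hadamard manifold satisfying $(\mathrm C_3)$, with negative definite curvature operator, on which all bounded harmonic functions are constant}. Thus the Anderson--Sullivan theorem holds as long as $(\mathrm C_k)$ excludes symmetric spaces of higher rank, and from that point on the Poisson boundary can be trivial. For the usual Ricci curvature the dividing line runs between the dimensions three and four.

Earlier extensions of the Anderson--Sullivan theorem assume a negative, possibly decaying, upper bound for all sectional curvatures \cite{hsu03}, Gromov hyperbolicity \cite{ancona90}, or a compact quotient of rank one \cite{ballmann}. For the Martin boundary see \cite{anderson-schoen}, \cite{ancona90}, \cite{cfl}. None of these assumptions follows from $(\mathrm C_2)$. For instance, $dt^2+\cosh^2t\,(dx^2+dy^2)$ satisfies $(\mathrm C_2)$ and contains a flat plane. In the opposite direction, Benjamini and Cao \cite{benjamini-cao} answered a question of Schoen and Yau by constructing simply connected manifolds of bounded geometry with a spectral gap and only constant bounded harmonic functions, with no sign condition on the curvature. Ancona \cite{ancona94} and Borb\'ely \cite{borbely} found Hadamard manifolds with $\sec\leq-1$ and unbounded curvature on which the Dirichlet problem is not solvable, but which still have many bounded harmonic functions \cite{atu}. We take from their work the idea of using a warping function to push Brownian motion sideways. The difficulty here is to do this with bounded curvature and uniformly negative Ricci curvature, and to erase all information about the starting point.

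We proceed as follows. Section \ref{sec:2} contains the curvature computations, and Section \ref{sec:3} the facts on Brownian motion that will be used. In Section \ref{sec:4} we show that under $(\mathrm C_2)$ the geodesics which run along wide, almost flat strips fill a set of subexponential growth. Brownian motion avoids such a set, and this yields Theorem \ref{thm:1}. In Section \ref{sec:5} we construct a slab, hyperbolic near both ends, in which Brownian motion forgets one horospherical coordinate. Theorem \ref{thm:2} is obtained by stacking such slabs.

\section{Hadamard manifolds and intermediate Ricci curvature}
\label{sec:2}

Let $\X=G/K$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The kernel of the Jacobi operator of $v\in\mathfrak p$ is the centralizer of $v$ in $\mathfrak p$. Hence $\X$ satisfies $(\mathrm C_k)$ exactly if this centralizer has dimension at most $k$ for all $v\neq0$. In higher rank the dimension is at least $3$ for $v$ on a wall, and for the two spaces named in the introduction it never exceeds $3$.

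For a general Hadamard manifold $M$ satisfying $(\mathrm C_2)$ we rescale the metric so that
\begin{equation}
\label{eq:hyp}
-1\leq\sec\leq0,\qquad \Ric_2\leq-c,\qquad 0<c\leq2 .
\end{equation}
Fix $o\in M$, put $r=d(o,\cdot)$, and let $\angle(y,y')$ be the angle at $o$ between $y$ and $y'$. The space $M(\infty)$ is identified with the unit sphere in $T_oM$, and $M\cup M(\infty)$ carries the cone topology.

\begin{lemma}
\label{lem:riccati}
Assume \eqref{eq:hyp}. Then the trace of $\Hess r$ on any $2$-plane orthogonal to $\nabla r$ is at least $c/2$. In particular, $\Delta r\geq c/2$. At a point at distance $L>0$ from a closed ball centred at $o$, the nearest point projection onto this ball multiplies two-dimensional areas by at most $e^{-cL/2}$.
\end{lemma}

\begin{proof}
Along a ray from $o$, the restriction $U$ of $\Hess r$ to $(\nabla r)^\perp$ satisfies $U'+U^2+R=0$, where $R$ is the Jacobi operator, and $1/r\leq U\leq\coth r$. Let $H$ be the trace of $U$ on a parallel field $E$ of $2$-planes. Then $H\geq2$ for $r\leq1$. For $r\geq1$ we have $U^2\leq2U$, so that
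\[
H'=-\tr_E R-\tr_E U^2\geq c-2H .
\]
Therefore $H\geq c/2$. If $J_1,J_2$ are independent normal Jacobi fields vanishing at $o$, the derivative of $\log|J_1\wedge J_2|$ is the trace of $U$ on their span. Since the differential of the projection annihilates $\nabla r$, the last assertion follows.
\end{proof}

Our examples will be assembled from multiply warped products, compare \cite{bishop-oneill}. Let $(B,g_B)$ be a surface with Gauss curvature $K_B$, let $F_1,\dots,F_m$ be positive functions on $B$, and put
\begin{equation}
\label{eq:warp}
g=g_B+\sum_{j=1}^mF_j^2\,dx_j^2\qquad\text{on } B\times\R^m .
\end{equation}
For a tangent vector $v$ let $v_B$ be its component along $B$, and let $v_F=(v_1,\dots,v_m)$ consist of its components along the unit vectors $F_j^{-1}\partial_{x_j}$.

\begin{lemma}
\label{lem:warp}
With $\zeta_j=e_jv_B-v_je_B$, the curvature tensor of \eqref{eq:warp} is given by
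\begin{align*}
-\langle R(v,e)e,v\rangle={}&-K_B\,|v_B\wedge e_B|^2+\sum_j\frac{\Hess F_j(\zeta_j,\zeta_j)}{F_j}\\
&+\sum_{i<j}\langle d\log F_i,d\log F_j\rangle\,(v_ie_j-v_je_i)^2 .
\end{align*}
If $K_B<0$, $\Hess F_j>0$ and $\langle dF_i,dF_j\rangle>0$ for all $i,j$, the curvature operator is negative definite.
\end{lemma}

\begin{proof}
The reflections in the coordinates $x_j$ are isometries. The curvature operator therefore preserves each of the spaces $\Lambda^2TB$, $TB\wedge\partial_{x_j}$ and $\R\,\partial_{x_i}\wedge\partial_{x_j}$. The slices $B\times\{x\}$ are totally geodesic, and
\[
\nabla_X\partial_{x_j}=(X\log F_j)\,\partial_{x_j}\quad (X\in TB),\qquad \nabla_{\partial_{x_i}}\partial_{x_j}=-\delta_{ij}F_j\nabla F_j .
\]
Hence the three blocks are $K_B$, $-\Hess F_j/F_j$ and $-\langle d\log F_i,d\log F_j\rangle$.
\end{proof}

\section{Review of Brownian motion}
\label{sec:3}

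Our references are \cite{hsu02} and \cite{revuz-yor}. Let $Z_t$ be a non-explosive diffusion on a Riemannian manifold, generated by $\LL=\Delta+V$, where $V$ is a smooth vector field. For $V=0$ it is called Brownian motion, and denoted by $W_t$. For smooth $u$, It\^o's formula reads
\begin{equation}
\label{eq:ito}
u(Z_t)=u(Z_0)+N^u_t+\int_0^t\LL u(Z_s)\,ds,\qquad \langle N^u\rangle_t=2\int_0^t|du|^2(Z_s)\,ds,
\end{equation}
where $N^u$ is a continuous local martingale. Almost surely, $N^u_t$ converges on the event $\langle N^u\rangle_\infty<\infty$, and is unbounded from above and from below on its complement. If $u$ is bounded and $\LL u=0$, then $u(Z_t)$ converges, and $u(z)=\EE_z\,u(Z_T)$ for every stopping time $T\leq\infty$. Conversely, the probability of leaving a domain through a given Borel subset of its boundary is an $\LL$-harmonic function of the starting point. For probability measures we write $\|\mu-\nu\|=\sup_E|\mu(E)-\nu(E)|$.

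\begin{lemma}
\label{lem:bm}
Let $M$ be a Hadamard manifold satisfying \eqref{eq:hyp}, and put $\lambda=c^2/16$. For $x\neq o$, $T\geq1$ and any Borel set $E\subset M$ one has
\begin{itemize}
\item[i)] $\PP_x\big(r(W_t)\geq ct/4\text{ for all }t\big)\geq1-e^{-c\,r(x)/4}$;
\item[ii)] $\PP_x\big(\sup_{t\leq T}d(x,W_t)\geq(n+1)T\big)\leq2e^{-T}$;
\item[iii)] $\PP_x(W_T\in E)\leq e^{-\lambda(T-1)}\vol E$.
\end{itemize}
\end{lemma}

\begin{proof}
The point $o$ is polar. By \eqref{eq:ito} and Lemma \ref{lem:riccati}, $r(W_t)\geq r(x)+\sqrt2\,B_t+ct/2$ with a standard real Brownian motion $B_t$, which gives i). By comparison with hyperbolic space, $e^{-nt}\cosh d(x,W_t)$ is a supermartingale, which gives ii). Finally, $\Delta r\geq c/2$ implies by Cheeger's inequality that the spectrum of $-\Delta$ lies in $[\lambda,\infty)$. The heat kernel satisfies $p_1(x,x)\leq(4\pi)^{-n/2}\leq1$ by comparison with Euclidean space. Thus
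\[
p_T(x,y)\leq e^{-\lambda(T-1)}p_1(x,x)^{1/2}p_1(y,y)^{1/2}\leq e^{-\lambda(T-1)} .\qedhere
\]
\end{proof}

\section{Flat strips and the Dirichlet problem at infinity}
\label{sec:4}

Throughout this section $M$ is a Hadamard manifold of dimension $n\geq3$ satisfying \eqref{eq:hyp}. Let $\Y$ be the class of all pointed Gromov--Hausdorff limits of sequences $(M,x_i)$, $x_i\in M$. By Gromov's compactness theorem and a diagonal argument, any sequence of spaces in $\Y$, with arbitrary base points, subconverges to a space in $\Y$. Each $Y\in\Y$ is a proper CAT(0) space. It also has curvature $\geq-1$ in the sense of Alexandrov, so that its geodesics do not branch \cite{bbi}. Since we assume no bounds on the derivatives of the curvature, $Y$ need not be smooth.

Two unit speed lines $\gamma,\gamma'$ in $Y$ are \emph{parallel} if $d(\gamma(t),\gamma'(t))$ is bounded, and hence constant. The union $P(\gamma)$ of the lines parallel to $\gamma$ is closed and convex, and splits isometrically as $\R\times C$, where $C$ is convex and the parallels are the lines $\R\times\{a\}$, see \cite{bridson-haefliger}, Theorem II.2.14.

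\begin{lemma}
\label{lem:parallel}
For every line $\gamma$ in a space $Y\in\Y$, the factor $C$ is isometric to a closed interval $I\subset\R$, which may be a point or unbounded.
\end{lemma}

\begin{proof}
As geodesics do not branch, it suffices to show that any three points $a_1,a_2,a_3\in C$ lie on a geodesic. Suppose they do not, and let $D$ be the diameter of the triangle they span. The midpoint $z$ of $[a_1,a_2]$ then has a distance $\rho>0$ from the union of the other two sides. Identify $C$ with $\{0\}\times C$, and consider the $1$-Lipschitz functions $\phi=\max(\rho-d(z,\cdot),0)$ and $\psi=d(a_1,\cdot)$. Integration around the triangle gives
\begin{equation}
\label{eq:loop}
\Big|\oint\phi\,d\psi\Big|=\rho^2 .
\end{equation}

Write $(Y,a_1)=\lim(M,x_i)$. By a diagonal argument, choose $o_i\in M$ which approximate $\gamma(-k_i)$, with $k_i\to\infty$ slowly enough. Then $d(o_i,\cdot)-d(o_i,x_i)$ converges to the Busemann function of $\gamma(-\infty)$ that vanishes at $a_1$, and segments towards $o_i$ converge to rays towards $\gamma(-\infty)$. Let $\Pi_i$ be the nearest point projection onto the closed ball about $o_i$ with radius $d(o_i,x_i)$.

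Fix $L>D+2$, and choose geodesic triangles in $M$ whose vertices converge to the points $(L,a_j)$. Fill them by the geodesic cones $\Sigma_i$ from the first vertex. By the curvature bounds, for large $i$ the area of $\Sigma_i$ is at most a constant $A$ that depends only on $D$. By Lemma \ref{lem:riccati}, the disc $\Pi_i\circ\Sigma_i$ then has area at most $Ae^{-c(L-D-2)/2}$. The boundary curves of these discs are uniformly Lipschitz, and converge uniformly to the triangle in $\{0\}\times C$. Define $\phi_i,\psi_i$ on $M$ like $\phi,\psi$, using points that converge to $z$ and $a_1$. The boundary integrals of $\phi_i\,d\psi_i$ converge to the integral in \eqref{eq:loop}, and by Stokes' theorem they are bounded by the areas of the discs. Thus $\rho^2\leq Ae^{-c(L-D-2)/2}$, which is false for large $L$.
\end{proof}

The next lemma is in the spirit of Wise's theorem that a cocompact CAT(0) $2$-complex without triplanes has isolated flats, see \cite{hruska}.

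\begin{lemma}
\label{lem:three}
Let $\gamma_1,\gamma_2,\gamma_3$ be lines in $Y\in\Y$, each of which bounds a flat half-plane. If $d(\gamma_i(t),\gamma_j(t))\leq1$ for all $i,j$ and all $t\leq0$, then two of the lines are parallel.
\end{lemma}

\begin{proof}
Parametrize the half-planes isometrically as $H_j(t,u)$, $u\geq0$, with $H_j(t,0)=\gamma_j(t)$. We first pass to a limit with base points $\gamma_1(-k)$, $k\to\infty$. The three lines become parallel, at distance at most $1$ from each other. By Lemma \ref{lem:parallel}, the limits of the half-planes have the form $\R\times I_j\subset\R\times I$, where the $I_j$ are half-lines whose end points are at most $1$ apart. Two of them, say $I_1$ and $I_2$, point in the same direction. The convex function
\[
\Phi(t,u)=d(H_1(t,u),H_2)
\]
therefore satisfies $\liminf_{t\to-\infty}\Phi(t,u)=0$ for every $u\geq1$. By convexity, $\Phi(\cdot,u)$ is then non-decreasing, and either vanishes identically or tends to $\infty$. If it vanishes identically for some $u\geq 1$, the line $H_1(\cdot,u)$ lies in $H_2$. It is then parallel to $\gamma_2$ as well as to $\gamma_1$, and we are done.

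Otherwise there is for each $u\geq1$ a unique $\tau(u)$ with $\Phi(\tau(u),u)=1$. The function $\tau$ is concave, because $\{\Phi\leq1\}$ is convex. Put $z_k=H_1(\tau(k),k)$. We claim that
\begin{equation}
\label{eq:far}
d(z_k,\gamma_2)\to\infty .
\end{equation}
Indeed, suppose that $d(z_k,\gamma_2(t_k))$ is bounded along a subsequence. Since $d(z_k,\gamma_1)=k$, we have $t_k>0$ for large $k$. Comparing first the values of the Busemann function of $\gamma_1(-\infty)=\gamma_2(-\infty)$, and then the distances to $\gamma_1(0)$, we obtain
\[
t_k=\tau(k)+O(1),\qquad t_k=\sqrt{\tau(k)^2+k^2}+O(1).
\]
These relations are incompatible, because $\tau(k)/k$ is bounded above by concavity. This proves \eqref{eq:far}.

Now pass to a limit with base points $z_k$. The half-plane $H_1$ converges to a complete flat plane $E_1$, and by \eqref{eq:far} also $H_2$ converges to a complete flat plane $E_2$. The tangent direction of the graph of $\tau$ is monotone, and so has a limit. Hence the graph converges to a line $\ell\subset E_1$, on which $d(\cdot,E_2)=1$. The segments in $E_2$ that join the projections of $\ell(\pm s)$ subconverge, as $s\to\infty$, to a line parallel to $\ell$. Both planes are therefore contained in $P(\ell)$. Lemma \ref{lem:parallel} gives $E_1=P(\ell)=E_2$, which contradicts $d(\ell,E_2)=1$.
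\end{proof}

We now return to $M$. All rays below start at $o$ and have unit speed. For two rays, $d(\gamma(t),\gamma'(t))$ is convex and non-decreasing in $t$.

\begin{definition}
Let $w$ be a positive integer and $s\geq w$. A ray $\gamma$ is $w$-wide at $s$ if for each $q\in\{1,\dots,w\}$ there is a ray $\gamma'$ such that $|d(\gamma(t),\gamma'(t))-q|\leq1/w$ whenever $|t-s|\leq w$.
\end{definition}

\begin{lemma}
\label{lem:branch}
For every $L>0$ there is a $w$ with the following property. If three rays $\gamma_1,\gamma_2,\gamma_3$ are $w$-wide at $s$, and the points $\gamma_j(s)$ are at most $1$ apart, then two of the points $\gamma_j(s+L)$ are at most $2$ apart.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $w\to\infty$, and pass to a limit with base points $\gamma_1(s)$. The maps $\gamma_j(s+\cdot)$ converge to lines whose mutual distances are at most $1$ for $t\leq0$, and at least $2$ for $t=L$. No two of them are parallel. If $\gamma$ is one of these lines, there is for each positive integer $q$ a line $\gamma'$ with $d(\gamma(t),\gamma'(t))=q$ for all $t$. Comparing distances from $o$ shows that $d(\gamma'(0),\gamma(t))\geq|t|$. Since also $d(\gamma'(0),\gamma(t))\geq q-|t|$, we get $d(\gamma'(0),\gamma)\geq q/2$. The interval in Lemma \ref{lem:parallel} is thus unbounded, and $\gamma$ bounds a flat half-plane. This contradicts Lemma \ref{lem:three}.
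\end{proof}

In Euclidean space, a ball of radius $r^{1/2}$ at distance $r$ from $o$ is seen under an angle of order $r^{-1/2}$. We shall show that in $M$ the angle is much smaller outside the set
\[
\Omega=\big\{y\in M:\ r(y)\geq4,\ \ \angle(y,y')\geq r(y)^{-3/4}\text{ for some }y'\text{ with }d(y,y')\leq r(y)^{1/2}\big\},
\]
and that this set is thin.

\begin{proposition}
\label{prop:thin}
For every $\eta>0$ there is a constant $C_\eta$ such that $\vol(\Omega\cap\{r\leq R\})\leq C_\eta e^{\eta R}$ for all $R$.
\end{proposition}

\begin{proof}
Fix $L$, let $w$ be given by Lemma \ref{lem:branch}, and let $R$ be large in terms of $w$. Put $s_0=R^{7/8}$ and $s_1=R-R^{7/8}$, and let $\mathcal R$ be the set of rays that are $w$-wide at every $s\in[s_0,s_1]$. Denote the ray through a point $y$ by $\gamma_y$.

Let $y\in\Omega$ with $R\leq r(y)\leq R+1$, and let $y'$ be as in the definition of $\Omega$. For $s\in[s_0,s_1]$ we have
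\[
d(\gamma_y(s),\gamma_{y'}(s))\geq2s_0\sin\big(\tfrac12\angle(y,y')\big)\geq w .
\]
Given $q\leq w$, there is consequently a point $z\in[y,y']$ for which $D(t)=d(\gamma_y(t),\gamma_z(t))$ satisfies $D(s)=q$. Now $D$ is convex, and $D(r(y))\leq2r(y)^{1/2}$. Its slope on $[0,s_1+w]$ is therefore at most $2(R+1)^{1/2}/(R^{7/8}-w)\leq w^{-2}$. This shows that $\gamma_y\in\mathcal R$.

Let $N(s)$ be the least number of sets of diameter at most $1$ that cover $\{\gamma(s):\gamma\in\mathcal R\}$. It is non-decreasing in $s$, and $N(s_0)\leq Ce^{(n-1)s_0}$ by volume comparison. Let $s\in[s_0,s_1]$, and consider the rays of $\mathcal R$ that lie in one of the covering sets at time $s$. By Lemma \ref{lem:branch}, at time $s+L$ they lie in the union of two closed balls of radius $2$. Hence $N(s+L)\leq C_0N(s)$, where $C_0$ depends only on $n$, and
\[
N(s_1)\leq Ce^{(n-1)s_0}C_0^{R/L+1}.
\]
Each point $y$ as above is within $s_0+1$ of $\gamma_y(s_1)$. It follows that
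\[
\vol(\Omega\cap\{R\leq r\leq R+1\})\leq C'e^{2(n-1)R^{7/8}}C_0^{R/L}
\]
for all large $R$. Since $L$ is arbitrary, the proposition follows.
\end{proof}

This leads to our first main result. The last step of its proof, the summation of angular increments along a Brownian path, is the usual one, compare \cite{sullivan}, \cite{hsu03}.

\begin{theorem}
\label{thm:1}
Let $M$ be a Hadamard manifold of dimension $n\geq3$ with bounded sectional curvature and $\Ric_2\leq-c<0$. Then Brownian motion on $M$ converges almost surely to a point of $M(\infty)$, and every continuous function on $M(\infty)$ has a unique continuous extension to $M\cup M(\infty)$ which is harmonic on $M$.
\end{theorem}

\begin{proof}
We may assume \eqref{eq:hyp}. We first show that for every $\epsilon>0$
\begin{equation}
\label{eq:angle}
\PP_x\Big(\sup_{t\geq 0}\angle(x,W_t)>\epsilon\Big)\longrightarrow0\qquad\text{as } R=r(x)\to\infty,
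\end{equation}
uniformly in $x$. Choose $a>0$ with $\arcsin((n+1)a)<\epsilon/2$, and put
\[
t_0=aR,\qquad t_{k+1}=t_k+t_k^{1/3},\qquad \Lambda=a^{-1}+n+1 .
\]
With probability tending to $1$, the following statements hold simultaneously for all $k\geq0$:
\begin{itemize}
\item[a)] $r(W_{t_k})\geq ct_k/4$;
\item[b)] $d(x,W_t)\leq(n+1)t_0$ on $[0,t_0]$, and $d(W_{t_k},W_t)\leq(n+1)t_k^{1/3}$ on $[t_k,t_{k+1}]$;
\item[c)] $W_{t_k}\notin\Omega\cap\{r\leq\Lambda t_k\}$.
\end{itemize}
For a) and b) this follows from Lemma \ref{lem:bm} i), ii) and the Markov property. By Lemma \ref{lem:bm} iii) and Proposition \ref{prop:thin} with $\eta=\lambda/(2\Lambda)$, statement c) fails with probability at most $C\sum_ke^{-\lambda t_k/2}$.

Assume a)--c), and let $R$ be large. By b), $\angle(x,W_t)<\epsilon/2$ for $t\leq t_0$, and $r(W_{t_k})\leq R+(n+1)t_k\leq\Lambda t_k$. Hence $W_{t_k}\notin\Omega$ by c). By a) and b), $d(W_{t_k},W_t)\leq r(W_{t_k})^{1/2}$ on $[t_k,t_{k+1}]$, so that $\angle(W_{t_k},W_t)\leq(ct_k/4)^{-3/4}$ on this interval. Since
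\[
\sum_kt_k^{-3/4}=\sum_kt_k^{-13/12}(t_{k+1}-t_k)=O(t_0^{-1/12}),
\]
we obtain \eqref{eq:angle}.

Almost surely $r(W_t)\to\infty$. Applying \eqref{eq:angle} at the hitting times of large spheres, we see that $W_t$ converges to a point $W_\infty\in M(\infty)$. For a continuous function $\phi$ on $M(\infty)$, the function $u(x)=\EE_x\,\phi(W_\infty)$ is harmonic by the strong Markov property, and has the boundary values $\phi$ by \eqref{eq:angle}. Uniqueness follows from the maximum principle.
\end{proof}

\section{Hadamard manifolds with the Liouville property}
\label{sec:5}

Let $n\geq4$ and $m=n-2$. We shall modify the horospherical form of the hyperbolic metric so that, over a long range of the height $r$, one horizontal direction $\theta$ expands only linearly. The other $m$ directions continue to expand exponentially, at rates which depend slightly on $\theta$. This dependence keeps $\Ric_3$ negative, and drives Brownian motion towards $\theta=0$.

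\subsection*{The model metrics}
Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Fix also a smooth function $f$ on $\R$ with $f''>0$ and
\[
f(r)=\tfrac34e^{r-1/4}\quad(r\leq\tfrac14),\qquad f(r)=\sqrt{1+r^2}\quad(r\geq2).
\]
It exists because the slope of the chord over $[\frac14,2]$ lies strictly between $f'(\frac14)=\frac34$ and $f'(2)=2/\sqrt5$. Put
\[
h=f'/f,\qquad b=\chi(4r)ff'.
\]
Thus $b=0$ for $r\leq0$, and $b=r$ for $r\geq2$. For $R\geq2$ define truncations by
\[
h_R=h+\chi(r-R)(1-h),\qquad b_R=\big(1-\chi(r/R-2)\big)\,b,
\]
and let $f_R$ be the solution of $f_R'=h_Rf_R$ which equals $f$ for $r\leq R$. We allow $R=\infty$, meaning that there is no truncation. One has
\begin{equation}
\label{eq:fb}
0<h\leq h_R\leq2,\qquad f\leq f_R,\qquad 0\leq b_R\leq\min(f,\,h_Rf_R^2).
\end{equation}
For $r\geq0$ one has in addition
\begin{equation}
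\label{eq:fb2}
fh\leq 1,\qquad 1/f=O(h),\qquad h'=O(h^2),\qquad b_R'=O(1),\qquad b_R''=O(h).
\end{equation}
Here and below, implied constants depend only on $f$, $\chi$ and $n$.

We choose a small $\kappa>0$, and then $\delta>0$ small in terms of $\kappa$. Both are independent of $R$. Define
\begin{align*}
\Gamma_0(\theta)&=\frac{\kappa^4}{3(\kappa^2+\theta^2)},\\
\Gamma(r,\theta)&=\Gamma_0(\theta)+10\,\delta\,\chi(|\theta|-1)\sin\big(|\theta|+\delta\log f(r)\big),\\
q_j(\theta)&=\cos(\theta+\alpha_j),\qquad \alpha_j=\frac{(2j-m-1)\pi}{2m},\qquad 1\leq j\leq m .
\end{align*}
The model metric on $\R^2\times\R^m$ is
\begin{equation}
\label{eq:model}
g_R=dr^2+f_R^2\,d\theta^2+\sum_{j=1}^mF_j^2\,dx_j^2,\qquad F_j=e^{r+b_R\Gamma}\cosh(\delta\,b_R\,q_j).
\end{equation}
The hyperbolic cosines will provide the curvature. The travelling wave in $\Gamma$ will carry Brownian motion into a bounded range of $\theta$, and $\Gamma_0$ will then force it to reach $\theta=0$.

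We call a metric \emph{standard} on a range of $r$ if it has there the form $dr^2+e^{2r}\sum\lambda_i^2dy_i^2$ with constants $\lambda_i>0$. It then has constant curvature $-1$. The metric $g_R$ is standard for $r\leq0$ and for $r\geq3R$, and agrees with $g_\infty$ for $r\leq R$.

\begin{proposition}
\label{prop:curv}
The curvature operator of $g_R$ is negative definite. There are constants $C,c>0$, independent of $R$, such that
\[
\sec\geq-C,\qquad \Ric_3\leq-c,\qquad 1\leq\Delta r\leq C .
\]
\end{proposition}

\begin{proof}
The base $dr^2+f_R^2d\theta^2$ has bounded curvature $K_B=-(h_R'+h_R^2)$. For $r\geq2$ we have $h<1$ and $h'<0$, and hence $h_R'\geq h'$. Thus $K_B\leq-f''/f<0$ everywhere.

Write $F_j=\frac12(e^{\psi_j^+}+e^{\psi_j^-})$, where $\psi_j^\pm=r+b_R(\Gamma\pm\delta q_j)$. We have $|\Gamma_0'|\leq\kappa/3$ and $|\Gamma_0''|\leq2/3$. Each of the functions $\gamma=\Gamma\pm\delta q_j$ therefore satisfies, for $r\geq0$,
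\[
|\gamma|,\,|\gamma_\theta|\leq\kappa,\qquad |\gamma_{\theta\theta}|\leq\tfrac34,\qquad \gamma_r,\,\gamma_{r\theta}=O(\kappa h),\qquad \gamma_{rr}=O(\kappa h^2).
\]
Let $\psi=r+b_R\gamma$. In the orthonormal frame $\partial_r,f_R^{-1}\partial_\theta$ we obtain from \eqref{eq:fb} and \eqref{eq:fb2} that $d\psi=dr+O(\kappa)$, and
\[
\Hess\psi=\begin{pmatrix}\psi_{rr}&(\psi_{r\theta}-h_R\psi_\theta)/f_R\\(\psi_{r\theta}-h_R\psi_\theta)/f_R&\psi_{\theta\theta}/f_R^2+h_R\psi_r\end{pmatrix}
=h_R\left[\begin{pmatrix}0&0\\0&p\end{pmatrix}+O(\kappa)\right],
\]
where $p=1+b_R\gamma_{\theta\theta}/(h_Rf_R^2)\in[\frac14,\frac74]$. For $r\leq0$ this is trivial. As $h_R\leq2$ and $\kappa$ is small,
\[
\Hess\psi+\tfrac12\,d\psi^2\geq \Hess\psi+\tfrac14h_R\,d\psi^2\geq\tfrac18h_R\,g_B .
\]
Now $\Hess F_j/F_j$ is a convex combination of the two forms $\Hess\psi_j^\pm+(d\psi_j^\pm)^2$, with weights proportional to $e^{\psi_j^\pm}$. In particular, it is bounded. At a given point let $\vartheta_j\in[-\frac\pi2,\frac\pi2)$ be congruent to $\theta+\alpha_j$ modulo $\pi$, and choose the sign $\sigma_j$ so that $\sigma_jq_j=\cos\vartheta_j\geq0$ and $\sigma_jq_j'=-\sin\vartheta_j$. The weight of $\psi_j^{\sigma_j}$ is at least $\frac12$. With $\omega_j=d\psi_j^{\sigma_j}$ we conclude that
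\begin{equation}
\label{eq:hess}
\frac{\Hess F_j}{F_j}\geq\tfrac18h_R\,g_B+\tfrac14\,\omega_j^2,\qquad d\log F_j=dr+O(\kappa).
\end{equation}
By Lemma \ref{lem:warp}, the curvature operator is negative definite and uniformly bounded. The bounds for $\Delta r=h_R+\sum\partial_r\log F_j$ follow as well, since $m\geq2$.

If $r\leq\frac14$ or $r\geq R+1$, then $h_R=1$ and $K_B=-1$, so that $\sec\leq-\frac18$. In the remaining range we have $b_R/f_R\geq3/(4e)$. For $i\neq j$ we have $|\vartheta_i-\vartheta_j|\geq\pi/m$, and hence $|\sin\vartheta_i-\sin\vartheta_j|\geq1-\cos(\pi/m)$. In our frame,
\[
\omega_i=(1,0)+O(\kappa),\qquad \omega_j-\omega_i=\delta\Big(O(1),\ \frac{b_R}{f_R}(\sin\vartheta_i-\sin\vartheta_j)\Big).
\]
For small $\kappa$ this gives $|\omega_i\wedge\omega_j|\geq c_0\delta$, with $c_0>0$ depending only on $n$. By Lemma \ref{lem:warp} and \eqref{eq:hess},
\[
-\langle R(v,e)e,v\rangle\geq Q_v(e):=\tfrac14\sum_j\big(e_j\,\omega_j(v_B)-v_j\,\omega_j(e_B)\big)^2+\tfrac12|v_F\wedge e_F|^2 .
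\]
Let $|v|=1$. The null space of the non-negative form $Q_v$ contains $v$, and we claim that its dimension is at most $3$. If $v_F\neq0$, a null vector $e$ satisfies $e_F=0$ after subtraction of a multiple of $v$, and then $\omega_j(e_B)=0$ for some $j$. The dimension is at most $2$ in this case. If $v_F=0$, then $\omega_j(v_B)$ vanishes for at most one $j$, and $e_j=0$ for all other $j$. This proves the claim. The trace of $Q_v$ on any $3$-plane orthogonal to $v$ is therefore positive. The vector $v$, the $3$-plane, and the covectors $\omega_j$, subject to $|\omega_j|\leq2$ and $|\omega_i\wedge\omega_j|\geq c_0\delta$, range over a compact set. Hence the trace has a positive lower bound independent of $R$.
\end{proof}

\subsection*{The diffusion on the base}
The Laplacian of $g_\infty$ is $\LL+\sum F_j^{-2}\partial_{x_j}^2$, where
\[
\LL=\partial_r^2+f^{-2}\partial_\theta^2+(h+V_r)\,\partial_r+f^{-2}V_\theta\,\partial_\theta,\qquad V=\sum_j\log F_j .
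\]
Since $q_j(-\theta)=q_{m+1-j}(\theta)$, the operator $\LL$ commutes with the reflection $\theta\mapsto-\theta$. Let $Z_t=(r_t,\theta_t)$ be the diffusion it generates on $\R^2$. Its drift coefficients are bounded, and its diffusion coefficients depend only on $r$, so it does not explode. By Proposition \ref{prop:curv}, almost surely
\begin{equation}
\label{eq:linear}
t/2\leq r_t\leq2Ct\qquad\text{for all large }t .
\end{equation}

\begin{lemma}
\label{lem:axis}
From any starting point, $Z_t$ almost surely meets the axis $\theta=0$ at arbitrarily large times.
\end{lemma}

\begin{proof}
For $r\geq2$ the first order part of $\LL$ is $m(a\,\partial_r+h\beta\,\partial_\theta)$, where
\[
a=1+O(\kappa)+\frac hm,\qquad \beta=\Gamma_\theta+\beta_1,\qquad \beta_1=\frac\delta m\sum_j\tanh(\delta rq_j)\,q_j' .
\]
The function $\beta_1$ is odd in $\theta$, and $|\beta_1|\leq\delta$. For $|\theta|\leq\pi/(4m)$ all $q_j$ are at least $\sin(\pi/4m)$. As $s/\cosh^2s$ is bounded, $\partial_\theta\beta_1=O(\delta)$ there, uniformly in $r$. Consequently,
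\[
\beta=-\tfrac23\,\theta\,(1+\theta^2/\kappa^2)^{-2}+O(\delta|\theta|).
\]
For all large $r$ we therefore have $a\leq\frac{25}{24}$, and, with some $c_1>0$,
\[
\beta\leq-c_1\theta\quad(0\leq\theta\leq4),\qquad \beta\leq-\tfrac58\theta\quad(0\leq\theta\leq\kappa/10).
\]
Put $\phi=\theta+\delta\log f$ and $u=f^{3/5}\theta$. If $\theta\geq2$ and $\cos\phi\leq-\frac12$, then $\beta\leq-5\delta+\delta$. Since $\log f$ and $f^{3/5}$ are concave for $r\geq2$, we obtain for all large $r$
\begin{align}
\LL\phi&\leq mh(\beta+\delta a)\leq0&&\text{if }\theta\geq2\text{ and }\cos\phi\leq-\tfrac12,\label{eq:L1}\\
\LL\theta&=mh\beta\leq-c_1h\theta&&\text{if }0\leq\theta\leq4,\label{eq:L2}\\
\LL u&\leq mhf^{3/5}\big(\tfrac35a\theta+\beta\big)\leq0&&\text{if }0\leq\theta\leq\kappa/10.\label{eq:L3}
\end{align}

By symmetry and the Markov property it suffices to show that the event that $\theta_t>0$ for all $t$ has probability zero. We argue pathwise on this event, using \eqref{eq:ito}. By \eqref{eq:linear}, the local martingales $N^\theta$ and $N^\phi$ have finite quadratic variation, and so converge.

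If $\theta_t\geq3$ for all large $t$, then $\phi(Z_t)\to\infty$, and $\phi(Z_t)$ crosses the intervals $[\frac{2\pi}3,\frac{4\pi}3]+2\pi k$ upwards at later and later times. By \eqref{eq:L1}, $N^\phi$ increases by at least $2\pi/3$ during each late crossing, which is impossible. Thus $\theta_t<3$ at arbitrarily large times. For the same reason, \eqref{eq:L2} allows only finitely many upward crossings of $[3,4]$ by $\theta_t$. Hence $0<\theta_t\leq4$ for all large $t$. Now \eqref{eq:L2} shows that $\theta_t$ converges, and that $\int^\infty h(r_t)\theta_t\,dt<\infty$. Since $\int^\infty h(r_t)\,dt=\infty$ by \eqref{eq:linear}, the limit is $0$.

By \eqref{eq:L3} we then have $\LL u(Z_t)\leq0$ for all large $t$. As $u(Z_t)>0$, the local martingale $N^u$ is bounded from below. On the other hand,
\[
\langle N^u\rangle_\infty\geq2\int_0^\infty f(r_t)^{-4/5}\,dt=\infty .
\]
This can only happen with probability zero.
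\end{proof}

For $z\in\R^2$ with $r(z)<R$, let $\nu_z^R$ be the distribution of $\theta_t$ at the first time when $r_t=R$, the starting point being $z$.

\begin{proposition}
\label{prop:base}
Every bounded solution of $\LL v=0$ on $\R^2$ is constant. Moreover, $\|\nu^R_z-\nu^R_{z'}\|\to0$ as $R\to\infty$, uniformly for $z,z'$ in compact sets.
\end{proposition}

\begin{proof}
The part of $v$ which is odd in $\theta$ is a bounded solution vanishing on the axis. By Lemma \ref{lem:axis} it is zero, so $v$ is even. Almost every folded path $(r_t,|\theta_t|)$ has the following properties: $r_t\to\infty$, it meets the axis at arbitrarily large times, and $v$ converges along it. Let $\xi,\xi'$ be arbitrary tails of two such paths. Choose a point of $\xi$ on the axis, then a point of $\xi'$ on the axis with larger $r$, and then a later point of $\xi$ on the axis with still larger $r$. The arc of $\xi$ between the first and the third point lies in the half-plane $\theta\geq0$, and so does the part of $\xi'$ which leads from the second point to infinity. By the Jordan curve theorem they intersect. Since the tails were arbitrary, the limits of $v$ along the two paths agree. As $v(z)=\EE_z\lim v(Z_t)$, the function $v$ is constant.

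If the second assertion failed, there would be $R_k\to\infty$ and Borel sets $E_k$ such that the functions $v_k(z)=\nu^{R_k}_z(E_k)$ oscillate by at least some $\epsilon>0$ on a fixed compact set. They satisfy $0\leq v_k\leq1$ and $\LL v_k=0$ for $r<R_k$. By elliptic estimates, a subsequence would converge to a non-constant bounded solution on $\R^2$.
\end{proof}

Thus the final value of $\theta$ retains almost no information about the initial one. Such information could still pass into the coordinates $x_j$, but this is prevented by starting low enough in the hyperbolic part. Let $\mu^R_p$ be the hitting distribution on $\{r=R\}$ of the Brownian motion of $g_\infty$, or equivalently of $g_R$, started at $p$.

\begin{lemma}
\label{lem:forget}
For every $\epsilon>0$ there is an $l\geq1$ with $e^{-l}\leq\epsilon$ and the following property. For every $D>0$ there is an $R\geq2$ such that
\[
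\|\mu^R_{(-l,\theta,x)}-\mu^R_{(-l,\theta',x)}\|\leq\epsilon\qquad\text{for all } |\theta|,|\theta'|\leq D,\ x\in\R^m .
\]
\end{lemma}

\begin{proof}
Let $T_0$ and $T_R$ be the hitting times of the levels $0$ and $R$. Conditionally on the path $Z$, the increments of the $x_j$ up to time $T_R$ are independent centred Gaussian variables with variances $2(S+S_j)$, where
\[
S=\int_0^{T_0}e^{-2r_t}\,dt,\qquad S_j=\int_{T_0}^{T_R}F_j(Z_t)^{-2}\,dt .
\]
Before $T_0$, the process $r_t$ is a real Brownian motion with constant drift. So the law of $S$ depends only on $l$, and $S\to\infty$ in probability as $l\to\infty$. Furthermore, $F_j^{-2}\leq e^{-2r}+e^{-r}$ by \eqref{eq:hess}, and $r_{T_0+t}\geq\sqrt2\,B_t+t$ with a standard real Brownian motion $B_t$. The $S_j$ are thus dominated by a finite random variable whose law does not depend on $l$, $\theta$ or $R$. The total variation distance between the Gaussian laws with variances $2(S+S_j)$ and $2S$ is $O(\sum S_j/S)$. We can therefore fix $l$ such that, for all $\theta$ and $R$, the measure $\mu^R_{(-l,\theta,x)}$ is within $\epsilon/4$ of the law of
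\[
\big(\theta_{T_R},\ x+\sqrt{2S}\,\mathbf n\big),
\]
where $\mathbf n$ is a standard Gaussian vector independent of $Z$.

Conditionally on $\mathbf n$ and on the path up to time $T_0$, the first entry has the law $\nu^R_{(0,\theta_{T_0})}$. For $|\theta|\leq D$ the laws of $\theta_{T_0}$ are tight. By Proposition \ref{prop:base}, for large $R$ the law of the pair is therefore within $\epsilon/4$ of the product of $\nu^R_{(0,0)}$ with the law of $x+\sqrt{2S}\,\mathbf n$. This product does not depend on $\theta$.
\end{proof}

We arrive at the second main result.

\begin{theorem}
\label{thm:2}
For every $n\geq4$ there is a complete smooth metric on $\R^n$ with negative definite curvature operator such that, for some constants $C,c>0$,
\[
-C\leq\sec<0,\qquad \Ric_3\leq-c,
\]
and such that every bounded harmonic function is constant.
\end{theorem}

On a Hadamard manifold a lower bound for the Ricci curvature implies one for $\sec$, and $\Ric_3\leq-c$ implies $\Ric\leq-c$. Moreover, $\Ric=\Ric_2$ in dimension three, and surfaces are covered by \cite{anderson}, \cite{sullivan}. The two theorems thus yield the following

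\begin{corollary}
Consider the Hadamard manifolds of dimension $n\geq2$ whose Ricci curvature is pinched between two negative constants. If $n\leq3$, the Dirichlet problem at infinity is solvable on all of them. If $n\geq4$, one of them has no non-constant bounded harmonic function. \qed
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We use coordinates $(r,y_1,\dots,y_{n-1})$. Put $\epsilon_k=2^{-k}$, let $l_k$ be given by Lemma \ref{lem:forget} for $\epsilon_k$, and let $i(k)\in\{1,\dots,n-1\}$ be congruent to $k$ modulo $n-1$. We start with $\rho_1=0$, $D_0=0$, and a standard metric on $\{r\leq0\}$.

Suppose that the metric has been defined on $\{r\leq\rho_k\}$, and is standard near $r=\rho_k$. Continue it by the same formula up to the level $s_k=\rho_k+2l_k$, and put $\tau_k=\rho_k+l_k$. Since $\Delta r\geq1$, Brownian motion started below the level $\tau_k$ reaches it almost surely. By Dini's theorem we can choose $D_k$ so large that the cube
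\[
Q_k=\{r=\tau_k,\ |y_i|\leq D_k\text{ for all }i\}
\]
has the following property:
\begin{equation}
\label{eq:cube}
\PP_p\big(W\text{ first meets }\{r=\tau_k\}\text{ in }Q_k\big)\geq1-\epsilon_k\qquad\text{for all }p\in A_k,
\end{equation}
where $A_k$ is the compact set $\{-k\leq r\leq\rho_k,\ |y_i|\leq D_{k-1}+k\}$. Above $s_k$ we insert the model metric $g_{R_k}$, with $r-s_k$ in place of $r$. We take for $\theta$ a constant multiple of $y_{i(k)}$, and for the $x_j$ constant multiples of the other $y_i$, the constants being chosen so that the metrics match. The number $R_k$ is given by Lemma \ref{lem:forget}, with $D=\max_{Q_k}|\theta|$. Put $\rho_{k+1}=s_k+3R_k+1$, which completes the inductive step.

The resulting metric on $\R^n$ is complete, because $|dr|=1$ and its coefficients are bounded from below on bounded ranges of $r$. Proposition \ref{prop:curv} gives the curvature bounds, as well as $\Delta r\geq1$. In particular, $e^{-r}$ is superharmonic, so that Brownian motion started in $Q_k$ ever reaches the level $\rho_k$ with probability at most $e^{-l_k}\leq\epsilon_k$.

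Let $u$ be harmonic with $0\leq u\leq1$. Denote by $\omega_i(k)$ the supremum of $|u(p)-u(p')|$ over all $p,p'\in Q_k$ which differ only in the coordinate $y_i$. The region $\{\rho_k\leq r\leq s_k+R_k\}$ is isometric to the region $\{-2l_k\leq r\leq R_k\}$ of the model. For a starting point in $Q_k$, the hitting distribution on $\{r=s_k+R_k\}$ is therefore within $\epsilon_k$ of the corresponding one in the model. Lemma \ref{lem:forget} gives
\[
\omega_{i(k)}(k)\leq3\epsilon_k .
\]
If $i\neq i(k)$, translations in $y_i$ are isometries of the region $\{\rho_k\leq r\leq\tau_{k+1}\}$. Until they leave this region, the Brownian motions from $p$ and $p'$ can be taken to be translates of each other. Since $Q_k\subset A_{k+1}$, it follows from \eqref{eq:cube} that both leave through $Q_{k+1}$ with probability at least $1-\epsilon_k-2\epsilon_{k+1}$. Hence
\[
\omega_i(k)\leq\omega_i(k+1)+2\epsilon_k\qquad(i\neq i(k)).
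\]
Every index occurs among $i(k),\dots,i(k+n-2)$. Thus $\omega_i(k)\leq3n\epsilon_k$ for all $i$, and the oscillation of $u$ on $Q_k$ is at most $3n^2\epsilon_k$. Any two points $p,p'\in\R^n$ lie in $A_k$ for all large $k$, so that \eqref{eq:cube} implies
\[
|u(p)-u(p')|\leq(3n^2+2)\,\epsilon_k .
\]
Letting $k\to\infty$, we see that $u$ is constant.
\end{proof}

\begin{remark}
Since $|dr|=1$ and $\Delta r\geq1$, the manifolds of Theorem \ref{thm:2} satisfy a linear isoperimetric inequality, the spectrum of $-\Delta$ lies in $[\frac14,\infty)$, and Brownian motion escapes at a linear rate. They share these properties with the symmetric spaces of non-compact type. Nevertheless, if Brownian motion converges in some metrizable compactification of one of them, its limit is almost surely a single point. No such compactification can therefore contain an analogue of the closed orbit $G/P$ of the Oshima compactification.
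\end{remark}

\begin{remark}
Our results concern bounded harmonic functions only. We do not decide whether $M(\infty)$ is the whole Poisson boundary under $(\mathrm C_2)$, nor whether $(\mathrm C_3)$ forces the existence of non-constant positive harmonic functions.
\end{remark}

\end{document}
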